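\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[headings]{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\X}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\bA}{\mathbf A}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\rcl}{\overline{\operatorname{cl}}}

\title{One-cycles on very general abelian varieties of dimension at most six}
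\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C15, 14C25, 14H40, 14K10}

\begin{document}

\begin{abstract}
We show that the rational Chow ring of a very general principally polarized abelian sixfold is not generated by divisors, nor by divisors together with finitely many other classes. More precisely, for $3\le g\le 6$, the one-cycles on a very general abelian $g$-fold span an infinite-dimensional vector space modulo rational equivalence and translations. For $g=3$ and $g=5$ this follows from theorems of Nori and Fakhruddin. The cases $g=4$ and $g=6$ appear to be new. The proof combines a topological criterion, valid in every dimension, with a degeneration of Weyl group covers of the line. We do not decide whether the resulting cycles are algebraically trivial.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The Hodge classes on a very general principally polarized abelian variety $A$ are the polynomials in the theta class. Far less is known about the Chow ring. Divisors generate a large subring of it, which contains all zero-cycles and is stable under translations and the Fourier transform. Since the standard operations never leave this subring, it is difficult to produce a single cycle outside it. This raises the following question.

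\begin{question}\label{q}
Let $A$ be a very general principally polarized abelian variety of dimension $g$. Is $\CH^*(A)_\Q$ generated by divisors? Is it at least finitely generated over the subring that they generate?
\end{question}

\noindent Both answers are positive for $g\le2$. Ceresa \cite{ceresa} showed that the first is negative for $g=3$. The closest earlier results are the following, and they give a negative answer to both questions for $g=3$ and $g=5$.

\begin{theorem*}[\cite{nori,fakhruddin}]
The Griffiths group of one-cycles on a very general principally polarized abelian variety of dimension $3$ or $5$ has infinite rank.
\end{theorem*}

\noindent These theorems use Jacobians and Prym varieties, which fill up the moduli space $\A_g$ only for $g\le5$. To our knowledge, no cycle outside the subring generated by divisors has been found for any $g\ge6$. For recent work on that subring itself, see \cite{voisin26}.

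We answer Question \ref{q} for all $g\le 6$. Let
\[
T(A):=\CH_1(A)_\Q\big/\langle\, t_{a*}z-z \mid a\in A,\ z\in\CH_1(A)_\Q\,\rangle
\]
be the space of one-cycles modulo translations. We prove the following theorem.

\begin{theorem}\label{main}
Let $A$ be a very general principally polarized abelian variety of dimension $g$, with $3\le g\le6$. Then $T(A)$ is infinite-dimensional.
\end{theorem}

\begin{corollary}\label{ring}
For such an $A$, the quotient of $\CH^*(A)_\Q$ by the ideal generated by $\Pic^0(A)$ is infinite-dimensional. In particular, $\CH^*(A)_\Q$ is not finitely generated over the subring generated by divisors.
\end{corollary}

\noindent Translates are algebraically equivalent, so Theorem \ref{main} is weaker than the corresponding statement for Griffiths groups. We do not prove that stronger statement for $g=4$ or $g=6$, and we leave Question \ref{q} open for $g\ge7$.

For $g=6$ we rely on the theorem of Alexeev, Donagi, Farkas, Izadi and Ortega \cite{adfio} that a general abelian sixfold is the Prym--Tyurin variety of a $27$-sheeted cover of $\p^1$ with monodromy group $W(E_6)$. This cover supplies an explicit cycle.

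\begin{theorem}\label{explicit}
The class of an Abel--Prym--Tyurin curve of type $E_6$ on a very general principally polarized abelian sixfold $A$ is not a polynomial in divisor classes in $\CH^*(A)_\Q$.
\end{theorem}

The proofs have two steps. A family $z$ of one-cycles on a polarized abelian scheme has topological invariants $\rcl_s(z)$, which lie in the cohomology of the base with coefficients in the primitive homology of the fibers. In Section \ref{sec:criterion} we combine Nori's isogeny argument \cite{nori} with Borel's vanishing theorem to obtain the following criterion. The terminology is defined in Section \ref{sec:prelim}.

\begin{theorem}\label{criterion}
Let $g\ge3$, and suppose that $T(A)$ is finite-dimensional for $A$ very general of dimension $g$. Then $\rcl_s(z)$ vanishes generically for every $s$ and every relative one-cycle $z$ on a dominant abelian scheme of relative dimension $g$.
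\end{theorem}

\noindent In Sections \ref{sec:covers} and \ref{sec:computation} we construct a family which violates this conclusion. We degenerate a Weyl group cover until its Prym--Tyurin variety becomes isogenous to a fixed product of two hyperelliptic Jacobians. The limit cycle still moves, and its invariant pairs with a primitive class to give a nonzero holomorphic form, as in Mumford's work on zero-cycles \cite{mumford}. The main theorems are deduced in Section \ref{sec:proofs}, and Section \ref{sec:remarks} discusses the limits of the method.

\section*{Notation}

\noindent Varieties are irreducible, and are defined over $\C$ unless another field is indicated. From now on, Chow groups and homology have rational coefficients. We write $*$ for the Pontryagin product.

For $n\ge3$, let $\A_g(n)=\Gamma(n)\backslash\mathfrak H_g$ be the moduli space with full level $n$ structure, and let $K_n$ be its function field. Put $K_\infty=\bigcup_nK_n$, and fix an algebraic closure $\Omega$ of $K_\infty$. We denote by $\bA$ the generic fiber of the universal family over any of the fields $K_n$.

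A point of $\A_g(\C)$ is called \emph{very general} if it lies on no proper closed subvariety defined over $\overline\Q$. If $A$ is very general, there is a field isomorphism $\Omega\simeq\C$ carrying $\bA_\Omega$ to $A$. We may therefore prove our statements for $\bA_\Omega$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Cycles modulo translations}
Let $A$ be an abelian variety of dimension $g$ over an algebraically closed field, and let $I\subset\CH_0(A)$ be the subspace of cycles of degree zero. Since $t_{a*}z=[a]*z$, we have
\[
T(A)=\CH_1(A)/I*\CH_1(A).
\]
Pushforward by an isogeny is bijective on rational Chow groups \cite{beauville86}, so a quasi-isogeny induces an isomorphism on $T$.

\begin{lemma}\label{nakayama}
If $w_1,\dots,w_r\in\CH_1(A)$ span $T(A)$, then their translates span $\CH_1(A)$.
\end{lemma}
\begin{proof}
Let $Q$ be the quotient of $\CH_1(A)$ by the span of the translates. Then $Q=I*Q$. By Bloch's theorem \cite{bloch} we have $I^{*(g+1)}=0$, so $Q=0$.
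\end{proof}

\subsection{Cohomology classes of relative cycles}
Let $f:\X\to S$ be a polarized abelian scheme of relative dimension $g$ over a smooth variety. Let $\HH$ be the local system with fibers $H_1(\X_t)$, so that $R^{2g-k}f_*\Q=\bigwedge^k\HH$. The eigenspaces of multiplication by integers split the Leray filtration of $f$ canonically; see \cite{dm}. The cohomology class of a cycle $z\in\CH^{g-d}(\X)$ thus has components
\[
\cl_s(z)\in H^s\big(S,\textstyle\bigwedge^{2d+s}\HH\big),\qquad s\ge0 .
\]
These are compatible with base change and with pushforward by homomorphisms. Applying this to the addition map gives
\begin{equation}\label{eq:product}
\cl_s(z*z')=\sum_{i+j=s}\pm\cl_i(z)\wedge\cl_j(z').
\end{equation}

\begin{definition}
Let $\omega\in H^0(S,\bigwedge^2\HH)$ be the bivector dual to the polarization, and put
\[
\p_k:=\textstyle\bigwedge^k\HH\big/\big(\omega\wedge\bigwedge^{k-2}\HH\big).
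\]
A \emph{relative one-cycle} is an element $z\in\CH^{g-1}(\X)$. We write $\rcl_s(z)\in H^s(S,\p_{s+2})$ for the image of $\cl_s(z)$.
\end{definition}

\noindent For $1\le k\le g$, the local system $\p_k$ comes from a nontrivial irreducible representation of $\Sp_{2g}$. It is zero for $k>g$. Infinitesimal versions of such invariants are studied in \cite{voisin14}.

\begin{definition}
We call $\X\to S$ \emph{dominant} if its geometric generic fiber is isogenous to the base change of $\bA$ along a $\C$-embedding $K_\infty\hookrightarrow\overline{\C(S)}$.
\end{definition}

\noindent The monodromy of a dominant abelian scheme is Zariski dense in $\Sp_{2g}$, so $H^0(S,\bigwedge^2\HH)=\Q\omega$. In particular, $\p_k$ does not depend on the polarization.

We use Borel's vanishing theorem in the range established by Tshishiku.

\begin{theorem}[\cite{borel,tshishiku}]\label{borel}
Let $g\ge3$, let $\Gamma\subset\Sp_{2g}(\Z)$ have finite index, and let $E$ be a nontrivial irreducible algebraic representation of $\Sp_{2g}$. Then $H^i(\Gamma,E)=0$ for $i<g$.
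\end{theorem}

\subsection{Generic vanishing}
Let $\mathbb V$ be a local system on a smooth variety $S$. We say that $c\in H^s(S,\mathbb V)$ \emph{vanishes generically} if it restricts to zero on a dense Zariski open subset. By the transfer map, this can be checked after any dominant \'etale base change.

\begin{lemma}\label{specialize}
If $c$ vanishes generically, then so does its restriction to any smooth locally closed subvariety $S_0\subset S$.
\end{lemma}
\begin{proof}
We may shrink $S$ around the generic point of $S_0$. By induction on the codimension, it suffices to treat a smooth principal divisor $i:S_0\hookrightarrow S$. After a further shrinking, $c$ vanishes on $S\setminus S_0$. The Gysin sequence then gives $c=i_*c'$, and $i^*c=c_1(N_{S_0/S})\cup c'=0$.
\end{proof}

\begin{lemma}\label{forms}
Let $S\to Y$ be a dominant morphism of smooth varieties, with $Y$ projective. The pullback of the class of a nonzero holomorphic form on $Y$ does not vanish generically.
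\end{lemma}
\begin{proof}
Let $U\subset S$ be a dense open subset. Choose a smooth compactification $\overline U$ with normal crossings boundary to which the morphism extends. The form pulls back to a nonzero holomorphic form on $\overline U$. Logarithmic forms on $\overline U$ inject into $H^*(U,\C)$ by \cite[\S3.2]{deligne}.
\end{proof}

\section{A criterion for infinite generation}\label{sec:criterion}

Throughout this section $g\ge3$.

\subsection{Descent to finite level}
The argument for the next lemma is due to Nori \cite{nori}, who applied it to the Griffiths group.

\begin{lemma}\label{descent}
If $T(\bA_\Omega)$ is finite-dimensional, then it is spanned by cycles defined over some $K_n$.
\end{lemma}
\begin{proof}
The group $N=\operatorname{Gal}(\Omega/K_\infty)$ acts on $T(\bA_\Omega)$ with open stabilizers. Since this space is finite-dimensional, the kernel $N_0$ of the action is open. Its fixed field $L$ is a finite Galois extension of $K_\infty$. We claim that $L=K_\infty$.

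An element $\gamma\in\Sp_{2g}(\Q)$ acts on $\mathfrak H_g$ and on $K_\infty$. It also defines a quasi-isogeny, over $K_\infty$, between $\bA$ and its conjugate by $\gamma$. Let $\sigma$ be an automorphism of $\Omega$ extending $\gamma$. Conjugation by $\sigma$, followed by this quasi-isogeny, is an automorphism $\Phi$ of $T(\bA_\Omega)$. As the quasi-isogeny is defined over $K_\infty$, we have
\[
\Phi\circ\tau=(\sigma\tau\sigma^{-1})\circ\Phi\qquad\text{for all }\tau\in N .
\]
Hence $\sigma$ normalizes $N_0$, and $\sigma(L)=L$.

Write $L=L_n\otimes_{K_n}K_\infty$ with $L_n/K_n$ finite. Let $R\subset\mathfrak H_g$ be the preimage of the branch locus of the normalization of $\A_g(n)$ in $L_n$. The maps between the spaces $\A_g(n)$ are \'etale, so $R$ depends only on $L$. It is therefore a proper closed subset stable under $\Sp_{2g}(\Q)$. Every orbit of this group is dense, so $R$ is empty. Thus $L_n$ corresponds to a subgroup of finite index in $\Gamma(n)$. By the congruence subgroup property \cite{bms}, $L_n$ embeds in $K_\infty$ over $K_n$. This proves the claim.

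So $N$ acts trivially on $T(\bA_\Omega)$. Every cycle then has the same class as the average of its $N$-conjugates, and this average is defined over some $K_n$.
\end{proof}

\subsection{Translates of cycles of finite level}

\begin{lemma}\label{level}
Let $z$ be a relative one-cycle on a dominant abelian scheme $\X\to S$, and let $F=\overline{\C(S)}$. Suppose that the image of $z$ under an isogeny $\X_F\to\bA_F$ is a linear combination of translates of cycles defined over $K_n$. Then $\rcl_s(z)$ vanishes generically for all $s$.
\end{lemma}
\begin{proof}
A one-cycle defined over $K_n$ extends, by taking closures, to a relative one-cycle $w$ on the universal family over $\A_g(n)$. We have
\[
\rcl_i(w)\in H^i(\Gamma(n),\p_{i+2})=0\qquad\text{for all }i\ge0 .
\]
This is Theorem \ref{borel} for $i\le g-2$, and the coefficients vanish for larger $i$.

After a dominant \'etale base change, we may assume that $S$ maps to $\A_g(n)$, and that the isogeny, the translations and the rational equivalence are all defined over $S$. The image of $z$ is then a combination of cycles $[a]*w$, where $a$ is a section and $w$ is pulled back from $\A_g(n)$. The ideal generated by $\omega$ is stable under exterior products, so \eqref{eq:product} gives $\rcl_s([a]*w)=0$.
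\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
By Lemmas \ref{nakayama} and \ref{descent}, $\CH_1(\bA_\Omega)$ is spanned by the translates of finitely many cycles $w_1,\dots,w_r$ defined over some $K_n$. Choose a countable subfield $k\subset K_n$ over which $\bA$ and the $w_i$ are defined.

Let $\X\to S$ be dominant, and let $F=\overline{\C(S)}$. Both $F$ and $\Omega$ are algebraically closed extensions of $k$ with the cardinality of the continuum, so they are isomorphic over $k$. Hence the translates of the $w_i$ also span $\CH_1(\bA_F)$, and Lemma \ref{level} applies to every $z$.
\end{proof}

\section{Weyl group covers of the line}\label{sec:covers}

From now on $3\le g\le6$, and $m:=\min(g,5)$.

\subsection{Roots and weights}
Let $W$ be the Weyl group of type $D_g$ if $g\le5$, and of type $E_6$ if $g=6$. Let $V$ be its reflection representation over $\Q$, which has dimension $g$, and let $M\subset V$ be the weight lattice. We use an orthogonal basis $e_1,\dots,e_g$ with $e_i^2=1$ for $i\le5$ and $e_6^2=3$. The roots are the vectors $\pm e_i\pm e_j$ with $i<j\le m$, together with
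\[
\pm\tfrac12(\epsilon_1e_1+\dots+\epsilon_5e_5+e_6),\qquad \epsilon_i=\pm1,\quad\textstyle\prod\epsilon_i=1,
\]
when $g=6$.

For $g\le5$, put $\lambda=\frac12(e_1+\dots+e_g)$. For $g=6$, put $\lambda=\frac23e_6$; its orbit consists of the $27$ weights
\[
\tfrac23e_6,\qquad \pm e_i-\tfrac13e_6\ \ (i\le5),\qquad \tfrac12\textstyle\sum_{i\le5}\epsilon_ie_i+\tfrac16e_6\ \ \big(\prod\epsilon_i=-1\big).
\]
In each case the orbit has the following property, where we write $\mu=\sum\mu_ie_i$.

\begin{itemize}
\item[$(\ast)$] The weights $\mu\in W\lambda$ with $\mu_1\mu_2\ne0$ are given by $\mu_i=\epsilon_i/2$ for $i\le m$, where $\epsilon$ runs over the $2^{m-1}$ sign vectors with a prescribed product. If $g=6$, all of them have the same coordinate $\mu_6$.
\end{itemize}

We fix the roots
\[
\alpha_1=e_1+e_2,\qquad\alpha_2=e_1-e_2,\qquad\beta_j=e_j-e_1\quad(3\le j\le m),
\]
and $\beta_6=\frac12(e_1+\dots+e_6)$ if $g=6$. The reflections in $\alpha_1,\alpha_2,\beta_3,\dots,\beta_m$ generate $W(D_m)$. For $g=6$, the group $W(D_5)$ permutes the $16$ remaining pairs of roots transitively. Hence the reflections in our $g$ roots generate $W$. Put $H=\langle s_{\alpha_1},s_{\alpha_2}\rangle\simeq(\Z/2)^2$.

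\subsection{The Prym--Tyurin family}
Consider connected Galois $W$-covers $C\to\p^1$ with $4g$ branch points, all of whose local monodromies are reflections. An Euler characteristic computation gives
\begin{equation}\label{eq:dim}
\dim\,(H_1(C)\otimes V)_W=4g-2\dim V=2g .
\end{equation}
The Prym--Tyurin variety of the cover is, up to isogeny, the abelian $g$-fold with this rational Hodge structure; see \cite{kanev95}.

\begin{theorem}[\cite{kanev06,beauville77,adfio}]\label{uniformization}
The Hurwitz space of these covers is irreducible, and its family of Prym--Tyurin varieties is dominant.
\end{theorem}
\begin{proof}
Irreducibility is the main result of \cite{kanev06}. Dominance for $g=6$ is the main result of \cite{adfio}. For $g\le5$, the covers are the Galois closures of towers $\widetilde X\to X\to\p^1$. Here $X\to\p^1$ is simply branched of degree $g$, the curve $X$ has genus $g+1$, and $\widetilde X\to X$ is a connected \'etale double cover. The Prym--Tyurin variety is the Prym variety of $\widetilde X/X$. A general curve of genus $g+1$ admits such a map to $\p^1$ because $g\ge3$, and the Prym map to $\A_g$ is dominant for $g\le5$ \cite{beauville77}.
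\end{proof}

Fix integers $g_1,g_2\ge1$ with $g_1+g_2=g$. Label the branch points
\[
p_1,\dots,p_{2g+4},\ q_3,q_3',\ \dots,\ q_g,q_g'\in\mathbb A^1 .
\]
Let $\Sigma^\circ$ be the space of such configurations of distinct points. Let $\Sigma\supset\Sigma^\circ$ be the larger space in which the coincidences $q_j=q_j'$, and no others, are allowed. Covers with a marked point over $\infty$ have a fine moduli space, finite \'etale over $\Sigma^\circ$.

Choose a configuration in which each $q_j'$ is very close to $q_j$. Choose standard loops based at $\infty$ such that the paths to $q_j$ and $q_j'$ run side by side. Assign to these loops the monodromies
\begin{equation}\label{eq:tuple}
\underbrace{s_{\alpha_1},\dots,s_{\alpha_1}}_{2g_1+2},\ \underbrace{s_{\alpha_2},\dots,s_{\alpha_2}}_{2g_2+2},\ s_{\beta_3},s_{\beta_3},\ \dots,\ s_{\beta_g},s_{\beta_g}.
\end{equation}
These $4g$ reflections generate $W$ and have product $1$. Let $S^\circ$ be the connected component of the moduli space containing the resulting cover, and let $\cC^\circ\to S^\circ$ be the universal curve.

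Let $\X^\circ$ be the abelian scheme of $W$-coinvariants of $\Pic^0(\cC^\circ/S^\circ)\otimes M$, with any polarization. It is dominant by Theorem \ref{uniformization}. For $\mu\in M$, define
\[
\psi_\mu:\cC^\circ\longrightarrow\X^\circ,\qquad x\longmapsto\Big(|W|\,x-\sum_{w\in W}wx\Big)\otimes\mu .
\]
These morphisms satisfy
\begin{equation}\label{eq:equivariance}
\psi_{\mu+\mu'}=\psi_\mu+\psi_{\mu'},\qquad\psi_{w\mu}(wx)=\psi_\mu(x).
\end{equation}
On each fiber, the divisor class of $\sum_w wx$ is independent of $x$. Hence $\delta\otimes\mu\mapsto\psi_{\mu*}\delta$ induces an isomorphism
\begin{equation}\label{eq:homology}
(H_1(\cC_t)\otimes V)_W\xrightarrow{\ \simeq\ }H_1(\X_t).
\end{equation}

\subsection{A degeneration}
Let $Y\to\p^1$ be the $H$-cover with the first $2g+4$ monodromies in \eqref{eq:tuple}. It is the fiber product of the double covers
\[
C_1=Y/s_{\alpha_2},\qquad C_2=Y/s_{\alpha_1},
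\]
which have genera $g_1$ and $g_2$. We now let each $q_j'$ collide with $q_j$. Collisions of this type were used in \cite{adfio} to make the Prym--Tyurin variety degenerate. Our roots are linearly independent, and the variety remains abelian.

\begin{lemma}\label{extension}
After $S^\circ$ is replaced by a dense open subset, there is a variety $S\supset S^\circ$, \'etale over $\Sigma$, and a point $t_0\in S$ with $q_j=q_j'$ for all $j$, such that:
\begin{enumerate}
\item $\cC^\circ$ extends to a family $\cC\to S$ of nodal curves with an action of $W$. The normalization of $\cC_{t_0}$ is $W\times_HY$. For each $j$, some point of $Y$ over $q_j$ maps to a node fixed by $s_{\beta_j}$.
\item $\X^\circ$ extends to a polarized abelian scheme $\X\to S$, and each $\psi_\mu$ extends to a morphism $\cC\to\X$.
\item These morphisms induce an isomorphism $(H_1(Y)\otimes V)_H\simeq H_1(\X_{t_0})$.
\end{enumerate}
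\end{lemma}
\begin{proof}
Near the limit configuration, the local fundamental group of $\Sigma^\circ$ is generated by the full twists of the pairs $q_j,q_j'$. These twists fix \eqref{eq:tuple}. The normalization of $\Sigma$ in $S^\circ$ is therefore \'etale at the limit point $t_0$. We take $S$ to be a sufficiently small Zariski neighborhood of $t_0$.

Let $\cC$ be the normalization of $\p^1\times S$ in $\cC^\circ$. Analytically near $(q_j,t_0)$, it is a disjoint union of copies of
\[
u^2=(x-q_j)(x-q_j').
\]
This is a family of nodal curves, and the reflection stabilizing a node acts by $u\mapsto-u$. The normalization of $\cC_{t_0}$ is branched only over the $p_i$, and its component through the marked point is $Y$. The lift, starting at the marked point, of the path from $\infty$ to $q_j$ lies in $Y$ and ends at a node fixed by $s_{\beta_j}$. This proves (1).

For $t\in S^\circ$ near $t_0$, specialization and normalization give maps
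\begin{equation}\label{eq:sandwich}
(H_1(\cC_t)\otimes V)_W\twoheadrightarrow(H_1(\cC_{t_0})\otimes V)_W\hookleftarrow(H_1(Y)\otimes V)_H .
\end{equation}
The group $H$ acts trivially on the orthogonal complement of $\alpha_1,\alpha_2$, and $Y/H=\p^1$. Therefore
\begin{equation}\label{eq:split}
(H_1(Y)\otimes V)_H=\big(H_1(C_1)\otimes\alpha_1\big)\oplus\big(H_1(C_2)\otimes\alpha_2\big).
\end{equation}
This space has dimension $2g$. By \eqref{eq:dim}, both maps in \eqref{eq:sandwich} are isomorphisms. The first is invariant under local monodromy, so the local monodromy of $\X^\circ$ near $t_0$ is trivial. By Grothendieck's extension theorem \cite{grothendieck}, $\X^\circ$ and its polarization extend over $S$.

The singularities of the total space $\cC$ are transversally of type $A_1$, so one blowup gives a resolution $\cC'\to\cC$ whose nontrivial fibers are rational curves. The fibers of $\X\to S$ contain no rational curves. Hence $\psi_\mu$ extends to the smooth variety $\cC'$, contracts these fibers, and descends to the normal variety $\cC$. This proves (2). Finally, (3) follows from \eqref{eq:homology} and \eqref{eq:sandwich}.
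\end{proof}

\section{The invariant of the Prym--Tyurin curve}\label{sec:computation}

Consider the relative one-cycle
\[
z:=\psi_{\lambda*}[\cC]\in\CH^{g-1}(\X).
\]
Up to an isogeny, a translation and a positive multiple, its general fiber is one of Beauville's special curves \cite{beauville82} for $g\le5$, and the Abel--Prym--Tyurin curve for $g=6$. The goal of this section is the following theorem.

\begin{theorem}\label{nonvanishing}
The class $\rcl_{m-2}(z)\in H^{m-2}(S,\p_m)$ does not vanish generically.
\end{theorem}

\subsection{Restriction to a constant family}
Let $S_0\subset S$ be the component through $t_0$ of the locus where the $p_i$ are fixed and $q_j=q_j'$ for all $j$. It is smooth, with \'etale coordinates $q_3,\dots,q_g$. By Lemma \ref{specialize}, it suffices to prove Theorem \ref{nonvanishing} over $S_0$, and we may make a dominant \'etale base change.

Over $S_0$, the normalized fibers of $\cC$ are pointed covers with fixed branch points, so they form the constant family $(W\times_HY)\times S_0$. After an \'etale base change, Lemma \ref{extension}(1) provides morphisms
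\[
y_j:S_0\to Y\qquad(3\le j\le g)
\]
such that $y_j(t)$ lies over $q_j$ and its image in $\cC_t$ is fixed by $s_{\beta_j}$. The morphism $(y_3,\dots,y_g):S_0\to Y^{g-2}$ is dominant.

From now on we restrict $\psi_\mu$ to $Y\times S_0$, and we put $\varphi_i=\psi_{\alpha_i}$. By \eqref{eq:equivariance}, $\varphi_i$ factors through $C_i\times S_0$ and is odd under the involution of $C_i$. By Lemma \ref{extension}(3) and \eqref{eq:split}, the two maps induce an isogeny
\[
J(C_1)\times J(C_2)\times S_0\longrightarrow\X|_{S_0}.
\]
Its kernel is a constant finite group, so $\X|_{S_0}=A_0\times S_0$ for a fixed abelian variety $A_0$. An odd map $C_i\to A_0$ is determined, up to a point of order two, by the homomorphism it induces on $J(C_i)$. Hence $\varphi_i$ is independent of $t\in S_0$. Summing over the components of $W\times_HY$ and using \eqref{eq:equivariance}, we get
\begin{equation}\label{eq:limit}
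z|_{S_0}=\frac{|W|}{4\,|W\lambda|}\sum_{\mu\in W\lambda}\psi_{\mu*}[Y\times S_0].
\end{equation}

We identify $H^1(A_0,\C)$ with the space of translation invariant complex $1$-forms. For such a form $u$, the form $\psi_\mu^*u$ on $Y\times S_0$ is additive in $\mu$. We extend it $\Q$-linearly to all $\mu\in V$.

\begin{lemma}\label{pullback}
We have
\[
\psi_\mu^*u=\frac{\mu_1+\mu_2}{2}\,\varphi_1^*u+\frac{\mu_1-\mu_2}{2}\,\varphi_2^*u+\sum_{j=3}^g\mu_j\,c_j(u),
\]
where each $c_j(u)$ is a $1$-form on $S_0$. For $3\le j\le m$,
\[
c_j(u)=\tfrac12\,y_j^*(\varphi_1^*u+\varphi_2^*u).
\]
\end{lemma}
\begin{proof}
Put $c_j(u)=\psi_{e_j}^*u$, so that the first formula holds by linearity. For $j\ge3$, choose a nonzero multiple $\nu\in M$ of $e_j$. It is fixed by $H$. Thus $\psi_\nu$ factors through $(Y/H)\times S_0=\p^1\times S_0$, and hence through $S_0$. So $c_j(u)$ is a form on $S_0$.

Since $s_{\beta_j}$ fixes the image of $y_j(t)$ and sends $\beta_j$ to $-\beta_j$, equation \eqref{eq:equivariance} gives $2\psi_{\beta_j}(y_j(t),t)=0$. Therefore $\psi_{\beta_j}^*u$ pulls back to zero along the section $t\mapsto(y_j(t),t)$. For $j\le m$ we have $\beta_j=e_j-\frac12(\alpha_1+\alpha_2)$, which gives the second formula.
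\end{proof}

\subsection{A primitive test class}
Define alternating forms on $H^1(A_0,\C)$ by
\[
\omega_i(u,v)=\int_Y\varphi_i^*u\wedge\varphi_i^*v\qquad(i=1,2).
\]
The images of $\varphi_1^*$ and $\varphi_2^*$ transform under different characters of $H$, so
\begin{equation}\label{eq:cross}
\int_Y\varphi_1^*u\wedge\varphi_2^*v=0 .
\end{equation}

\begin{lemma}\label{omega}
Over $S_0$, the bivector $\omega$ is a nonzero multiple of $\omega_1+\omega_2$.
\end{lemma}
\begin{proof}
Since $\X$ is dominant, $\cl_0(z)$ is a multiple of $\omega$. By \eqref{eq:limit}, \eqref{eq:cross} and Lemma \ref{pullback}, its restriction to $S_0$ is a positive multiple of
\[
\sum_{\mu\in W\lambda}\big((\mu,\alpha_1)^2\omega_1+(\mu,\alpha_2)^2\omega_2\big).
\]
The two coefficients are positive, and they are equal because $\alpha_1$ and $\alpha_2$ are conjugate under $W$.
\end{proof}

We have $H^{1,0}(A_0)=U_1\oplus U_2$, where $U_1=\ker\varphi_2^*$ and $U_2=\ker\varphi_1^*$. The map $\varphi_i^*$ identifies $U_i$ with $H^{1,0}(C_i)$. Choose a basis of $U_i$ which is orthonormal for the Hermitian form $\sqrt{-1}\,\omega_i(u,\bar v)$. Pick basis vectors $a\in U_1$ and $b\in U_2$. Since $m\le g$, we can pick $m-2$ further distinct vectors $u_3,\dots,u_m$ from the union of the two bases. Put
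\[
\eta=u_3\wedge\dots\wedge u_m\wedge(a\wedge\bar a-b\wedge\bar b)\in H^m(A_0,\C).
\]
By orthonormality, the contractions of $\eta$ are
\begin{equation}\label{eq:contract}
\iota_{\omega_1}\eta=-\iota_{\omega_2}\eta=-\sqrt{-1}\;u_3\wedge\dots\wedge u_m .
\end{equation}
Lemma \ref{omega} now gives $\iota_\omega\eta=0$. Thus $\eta$ is a linear functional on the constant local system $\p_m|_{S_0}\otimes\C$.

\subsection{The computation}

\begin{proof}[Proof of Theorem \ref{nonvanishing}]
Write $\sim$ for equality up to a nonzero constant. On $A_0\times S_0$ the classes $\cl_s$ are K\"unneth components. By \eqref{eq:limit}, the class $\langle\rcl_{m-2}(z),\eta\rangle\in H^{m-2}(S_0,\C)$ is therefore represented, up to a nonzero constant, by the form
\[
\Theta=\sum_{\mu\in W\lambda}\int_Y\psi_\mu^*\eta .
\]
Expand $\psi_\mu^*\eta$ by Lemma \ref{pullback}. Integration over $Y$ keeps the terms in which exactly two factors are forms on $Y$. By \eqref{eq:cross}, it has the effect of contracting $\eta$ with
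\[
\Big(\frac{\mu_1+\mu_2}{2}\Big)^2\omega_1+\Big(\frac{\mu_1-\mu_2}{2}\Big)^2\omega_2
\]
and applying $\sum_j\mu_jc_j$ to the remaining factors. The difference of the two coefficients is $\mu_1\mu_2$. So \eqref{eq:contract} gives
\[
\Theta\sim\sum_{\mu\in W\lambda}\mu_1\mu_2\bigwedge_{k=3}^m\Big(\sum_{j=3}^g\mu_j\,c_j(u_k)\Big).
\]

By $(\ast)$, this is a sum over the sign vectors $(\epsilon_1,\dots,\epsilon_m)$ with a prescribed product. The sum of a monomial in the $\epsilon_i$ over these vectors is zero unless its exponents are all even or all odd. In our expression $\epsilon_1$ and $\epsilon_2$ have exponent one. So each of $\epsilon_3,\dots,\epsilon_m$ must occur in a term that survives. The exterior product has only $m-2$ factors, so each occurs exactly once, and the terms involving $c_6$ drop out when $g=6$. All the surviving terms carry the same monomial $\epsilon_1\cdots\epsilon_m$, which is constant.

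Put $v_k=\varphi_1^*u_k+\varphi_2^*u_k$. The second formula of Lemma \ref{pullback} now yields
\[
\Theta\sim\sum_\sigma y_{\sigma(3)}^*v_3\wedge\dots\wedge y_{\sigma(m)}^*v_m ,
\]
where $\sigma$ runs over the permutations of $\{3,\dots,m\}$. This is the pullback, under the dominant morphism $(y_3,\dots,y_m):S_0\to Y^{m-2}$, of the holomorphic form
\[
\sum_\sigma\operatorname{sgn}(\sigma)\,v_{\sigma(3)}\otimes\dots\otimes v_{\sigma(m)}\in H^{1,0}(Y)^{\otimes(m-2)}=H^{m-2,0}(Y^{m-2}).
\]
The map $\varphi_1^*+\varphi_2^*$ is injective, so the $v_k$ are linearly independent and this form is nonzero. By Lemma \ref{forms}, the class of $\Theta$ does not vanish generically on $S_0$. The theorem follows from Lemma \ref{specialize}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{main}]
The abelian scheme $\X\to S$ is dominant by Theorem \ref{uniformization}. If $T(A)$ were finite-dimensional, then $\rcl_{m-2}(z)$ would vanish generically by Theorem \ref{criterion}. This contradicts Theorem \ref{nonvanishing}.
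\end{proof}

\begin{proof}[Proof of Corollary \ref{ring}]
The Fourier transform is a linear automorphism of $\CH^*(A)$. It turns Pontryagin products into intersection products, and it sends $[a]$ to $\exp(P_a)$, where $a\mapsto P_a$ is an isomorphism $A\simeq\Pic^0(A)$ \cite{beauville86}. It therefore carries $I*\CH^*(A)$ onto the ideal generated by $\Pic^0(A)$. The space $T(A)$ is a direct summand of $\CH^*(A)/I*\CH^*(A)$, so the first assertion follows from Theorem \ref{main}.

Suppose that $\CH^*(A)$ were generated by divisors and finitely many other classes. Its quotient by the ideal generated by $\Pic^0(A)$ would then be a finitely generated graded $\Q$-algebra, equal to $\Q$ in degree zero and vanishing above degree $g$. Such an algebra is finite-dimensional, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
The Prym--Tyurin map from the irreducible Hurwitz space to $\A_6$ is generically finite and defined over $\overline\Q$. A cover lying over a very general sixfold is therefore itself very general. The subring generated by divisors is preserved by isogenies and translations. So it suffices to show that the image of $z$ in $\CH_1(\bA_F)$, where $F=\overline{\C(S)}$, is not a polynomial in divisors.

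We have $\CH^1(\bA_F)=\Q\theta\oplus\Pic^0(\bA_F)_\Q$, with $\theta$ an ample class defined over $K_3$. The fifth powers of the elements of the affine hyperplane $\theta+\Pic^0(\bA_F)_\Q$ span all products of five divisors. Each such power is a translate of $\theta^5$. If the image of $z$ were a polynomial in divisors, Lemma \ref{level} would thus imply that $\rcl_3(z)$ vanishes generically. This contradicts Theorem \ref{nonvanishing}.
\end{proof}

\section{Remarks on higher dimensions and algebraic equivalence}\label{sec:remarks}

Theorem \ref{criterion} holds for every $g\ge3$. The restriction to $g\le6$ comes from the supply of curves. Covers with reflection monodromy in a Weyl group of rank $r$, whose Prym--Tyurin varieties have dimension $g$, depend on $2(g+r)-3$ parameters. For the exceptional groups and $g\ge7$ this is less than $\dim\A_g$, while the classical groups give only Jacobians and Prym varieties. A different source of cycles is therefore needed for $g\ge7$.

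The nonvanishing in Theorem \ref{nonvanishing} is detected over $S_0$, where the cycle varies only through translations of its components. It survives in $T(A)$ because the classes $\omega_1$ and $\omega_2$ do not deform separately to the general fiber. The computation gives no obstruction to algebraic equivalence, and it leaves open whether the Griffiths group of a very general abelian fourfold or sixfold has positive rank.

\end{document}
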